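\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathbf V}
\newcommand{\B}{\mathbf B}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\w}{\mathsf w}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}

\begin{document}
\title[Finite dimensional representations via quiver $\D$-modules]
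{Finite dimensional representations of wreath product symplectic reflection algebras via $\D$-modules on quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Symplectic reflection algebras were introduced by Etingof and Ginzburg \cite{EG}. Their main infinite series is attached to the wreath products $\Gamma_n=S_n\ltimes\Gamma^n$, where $\Gamma$ is a nontrivial finite subgroup of $SL_2(\C)$. For cyclic $\Gamma$ these are the rational Cherednik algebras of the groups $G(\ell,1,n)$. For $\Gamma=\Z/2$ they describe the degenerate double affine Hecke algebra (dDAHA) of type $BC_n$ near the identity of the torus.

The paper \cite{CEE} produces representations of the Cherednik algebra of type $A$ from $\D$-modules on $\mathfrak{sl}_N$, and obtains its finite dimensional irreducible representations in this way. Etingof, Freund and Ma \cite{EFM} found the analogous functor in type $BC_n$, defined on twisted $\D$-modules on $GL_{p+q}/GL_p\times GL_q$, and proposed using it to connect the two representation theories. Montarani \cite{Mon} extended the infinitesimal version of their functor to all quivers, and hence to all $\Gamma$. These two papers do not determine which representations the functors produce.

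The finite dimensional irreducible representations of the wreath product algebras were classified for $n=1$ in \cite{CBH}, and some families for $n>1$ were constructed in \cite{EM,Gan}. Their number was conjectured by Etingof \cite{E1} and computed by Bezrukavnikov and Losev \cite{BL}, who also found the span of their characteristic cycles. For cyclic $\Gamma$, category $\mathcal O$ provides a classification \cite{SV} and a character formula \cite{RSVV}. For integral quantization parameters there is a link with canonical bases, due to Webster \cite{We}. If $\Gamma$ is not cyclic there is no category $\mathcal O$. To our knowledge, neither a construction of the individual representations nor their characters have been known in general.

Our main result, Theorem \ref{main}, solves both problems for every $\Gamma$, every $n$, and all parameters with $tk\ne0$. \emph{Every finite dimensional irreducible representation is the image of a simple holonomic $\D$-module under the functor of \cite{EFM,Mon}.} Specifically, the parameter singles out a set of integral roots of the McKay quiver, and so a Kac--Moody algebra. To each element $b$ of its canonical basis we attach a simple twisted equivariant $\D$-module $M_b$ on a space of quiver representations. As $b$ runs over an explicit finite set, the images of the $M_b$ list the finite dimensional irreducible representations without repetition. The $\Gamma_n$-character of the image of $M_b$, and in particular its dimension, is given by a constant term formula whose only input is the expansion of $b$ in monomials. For $\Gamma=\Z/2$ it follows that the original functor of \cite{EFM} yields every finite dimensional irreducible dDAHA module on which the generators $X_i$ are unipotent (Theorem \ref{bc}).

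The modules $M_b$ come from a twisted form of Lusztig's construction \cite{Lu}; the appearance of the integral roots is parallel to \cite{LY}. The functor turns Lusztig's induction into a product of vertex operators, acting on characters of wreath products as in \cite{FJW}. Construction, irreducibility, inequivalence and the character formula do not depend on \cite{BL}. We use the count of \cite{BL} once, to see that the list is complete. The case $k=0$ reduces to $n=1$ by Clifford theory. We do not treat $t=0$, where all irreducible representations are finite dimensional.

Section 2 fixes the definitions. Section 3 constructs the functor and shows that it preserves irreducibility. Section 4 constructs the modules $M_b$. Section 5 states and proves the main theorem, and Section 6 applies it to the dDAHA of type $BC_n$.

\section{Definitions and notations}

\subsection{The symplectic reflection algebra}

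Let $L=\C^2$ have basis $x,y$ and symplectic form $\omega$ with $\omega(x,y)=1$. Let $N_i$, $i\in I$, be the irreducible representations of $\Gamma\subset SL(L)$. Put $\delta_i=\dim N_i$, and let $\mathbf 1_i\in\C\Gamma$ be the central idempotents. For $\alpha,\lambda\in\C^I$ and $\gamma\in\Gamma$ write
$$\lambda\cdot\alpha=\sum_i\lambda_i\alpha_i,\qquad \alpha(\gamma)=\sum_i\alpha_i\tr_{N_i}\gamma.$$
A subscript $m$ or $l$ places an element in the corresponding factor, and $s_{ml}\in S_n$ is a transposition.

\begin{definition}
For $\lambda\in\C^I$ and $n\ge1$, the algebra $H_n(\lambda)$ is the quotient of $T(L^{\oplus n})\rtimes\Gamma_n$ by the relations
\begin{align}
[u_m,u'_l]&=\frac1{|\Gamma|}\sum_{\gamma}\omega(\gamma u,u')\,s_{ml}\gamma_m\gamma_l^{-1}\qquad(u,u'\in L,\ m\ne l),\label{rel1}\\
[x_m,y_m]&=\sum_i\frac{\lambda_i}{\delta_i}(\mathbf 1_i)_m-\frac1{|\Gamma|}\sum_{l\ne m}\sum_\gamma s_{ml}\gamma_m\gamma_l^{-1}.\label{rel2}
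\end{align}
\end{definition}

Every algebra $H_{t,k,c}(\Gamma_n)$ with $k\ne0$ takes this form after rescaling $L$, and $t$ is a nonzero multiple of $\lambda\cdot\delta$; see \cite{GG}. The substitution $s_{ml}\mapsto-s_{ml}$, $u\mapsto\sqrt{-1}\,u$ identifies $H_n(\lambda)$ with $H_n(-\lambda)$. So when $tk\neq0$ we may assume that
\begin{equation}\label{pos}
\lambda\cdot\delta\notin\Q_{\le0}.
\end{equation}
We do so from now on.

\subsection{Integral roots}

The McKay graph of $\Gamma$ is an affine Dynkin diagram with vertex set $I$. Let $\epsilon_i$ be the standard basis of $\Z^I$, and put
$$(\epsilon_i,\epsilon_j)=2\delta_{ij}-\dim\Hom_\Gamma(N_i,L\otimes N_j).$$
This form is positive semidefinite, with radical $\Z\delta$. A \emph{root} is a nonzero $\eta\in\Z^I$ with $(\eta,\eta)\le2$, and it is \emph{real} if $(\eta,\eta)=2$. Every root is positive or negative. Call a root \emph{integral} if $\lambda\cdot\eta\in\Z$.

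Let $\Pi$ be the set of positive integral real roots which are not sums of two or more positive integral roots. By induction on height, every positive integral root is a sum of elements of $\Pi$ and positive multiples of $\delta$.

\begin{lemma}\label{roots}
Let $\beta\in\Pi$.
\begin{enumerate}
\item[i)] We have $(\beta,\beta')\le0$ for all $\beta'\in\Pi\setminus\{\beta\}$. In particular, $\Pi$ is finite.
\item[ii)] If $k\beta$ is a sum of positive integral roots, then all of them equal $\beta$.
\item[iii)] The reflection $s_\beta$ permutes the positive integral real roots other than $\beta$. Every integral real root is conjugate to an element of $\Pi$ under the group generated by these reflections.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(\beta,\beta')>0$, then $\beta-\beta'$ is an integral root, which contradicts the definition of $\Pi$. So distinct elements of $\Pi$ are distinct modulo $\delta$, and i) follows.

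For ii), refine the sum to $k\beta=k'\beta+\eta$, where $\eta$ is a sum of other elements of $\Pi$ and positive multiples of $\delta$. Then $k\ge k'$, while $2(k-k')=(\eta,\beta)\le0$. So $\eta=0$. Hence each of the original roots is a multiple of $\beta$, and so equals $\beta$.

If $\eta$ is a positive integral real root and $s_\beta\eta$ is negative, then $(\eta,\beta)\beta=\eta+(-s_\beta\eta)$, so $\eta=\beta$ by ii). Finally, $(\eta,\eta)>0$ forces $(\eta,\beta')>0$ for some $\beta'\in\Pi$, and we conclude by induction on height.
\end{proof}

\subsection{The canonical basis}

Let $\n$ be the positive part of the Kac--Moody algebra with Cartan matrix $((\beta,\beta'))_{\beta,\beta'\in\Pi}$, and let $e_\beta$ be its generators. For a sequence $\bb=(\beta_1,\dots,\beta_r)$ in $\Pi$, put $e_\bb=e_{\beta_1}\cdots e_{\beta_r}$.

We use the following facts from \cite[Chapters 1, 14, 33]{Lu}. The quantum analog $\mathbf f$ of $U(\n)$ is the quotient of the free $\Q(v)$-algebra on the $e_\beta$ by the radical of the form
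\begin{equation}\label{form}
(e_\bb,e_{\bb'})=(1-v^{-2})^{-r}\sum_{w}\ \prod_{a<c,\ w(a)>w(c)}v^{(\beta_a,\beta_c)}.
\end{equation}
Here $w$ runs over the permutations with $\beta'_{w(a)}=\beta_a$ for all $a$. The $\Z[v^{\pm1}]$-subalgebra $\mathbf f_\Z$ generated by the divided powers $e_\beta^k/[k]!$ specializes to $U(\n)$ at $v=1$. It has a canonical basis $\B$. Each $b\in\B$ is homogeneous, is fixed by the involution $v\mapsto v^{-1}$, $e_\beta\mapsto e_\beta$, and satisfies $(b,b)\in1+v^{-1}\Z[[v^{-1}]]$.

For $\Lambda:\Pi\to\N$, consider the irreducible module of lowest weight $-\Lambda$. Let $\B(\Lambda)$ be the set of $b\in\B$ which do not kill its lowest vector. Applying these elements to that vector gives a basis of the module.

The set $\Pi$ can be linearly dependent in $\Z^I$. The degree of $b$ is a multiset of elements of $\Pi$, and we denote its sum by $|b|\in\N^I$. We also fix a total order on $\Pi$ and put
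$$\sigma(\bb)=\prod_{a<c,\ \beta_a>\beta_c}(-1)^{(\beta_a,\beta_c)}.$$

\section{Construction of the functor $F_\alpha$}

\subsection{Notations}

Let $\alpha\in\N^I$, $V_i=\C^{\alpha_i}$ and $\V=\bigoplus_iV_i\otimes N_i$. The centralizer of $\Gamma$ in $GL(\V)$ is $G=\prod_iGL(V_i)$. Let $\g$ be its Lie algebra, with matrix units $E^i_{ac}$.

The space $\mathsf M=\Hom_\Gamma(L,\End\V)$ is a symplectic subspace of $L^*\otimes\End\V$. Each $u\in L$ gives a matrix $\mathbf u\in\C[\mathsf M]\otimes\End\V$. The Weyl algebra $\W$ of $\mathsf M$ is generated by the entries of matrices $\hat u\in\W\otimes\End\V$. They depend linearly on $u$ and satisfy $\gamma\hat u\gamma^{-1}=\widehat{\gamma u}$ and
\begin{equation}\label{weyl}
[\hat u_1,\hat u'_2]=\frac1{|\Gamma|}\sum_\gamma\omega(\gamma u,u')\,s_{12}\gamma_1\gamma_2^{-1}\quad\text{in }\W\otimes\End(\V^{\otimes2}).
\end{equation}
The group $G$ acts on $\W$ so that the matrices $\hat u$ are invariant. Let $\w:\C[\mathsf M]\to\W$ be the symmetrization map, and put
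$$\phi(\xi)=\w\big(\tr(\xi[\mathbf x,\mathbf y])\big),\qquad\xi\in\g.$$
This is the quantum moment map: $[\phi(\xi),\cdot\,]$ is the action of $\xi$ on $\W$. Put
$$\chi_i=\lambda_i+\tfrac12(\alpha,\epsilon_i),\qquad\chi(\xi)=\sum_i\chi_i\tr_{V_i}\xi,\qquad n(\alpha)=\chi\cdot\alpha=\lambda\cdot\alpha+\tfrac12(\alpha,\alpha).$$
Let $\mathcal C_\alpha$ be the category of $\W$-modules on which $\phi-\chi$ integrates to an algebraic action of $G$. The scalars $z\in\C^*\subset G$ act on such a module by $z^{-n(\alpha)}$.

Choose an orientation of the McKay graph, and let $R$ be the space of representations of this quiver in the spaces $V_i$. Then $\mathsf M=R\oplus R^*$ (see \cite{CBH}) and $\W=\D(R)$. The element $\phi(\xi)$ is the vector field of $\xi$ minus $\frac12\tr_R\xi$. The coefficient of $\tr_{V_i}\xi$ in $\tr_R\xi$ is congruent to $(\alpha,\epsilon_i)$ modulo $2$. Hence $\mathcal C_\alpha$ is the category of $\D$-modules on $R$ which are equivariant with twist $\lambda$ modulo $\Z^I$. Note that $\mathcal C_\alpha$ itself does not depend on the orientation.

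\subsection{Construction of the functor $F_\alpha$}

Suppose that $n=n(\alpha)$ is a positive integer. For $M\in\mathcal C_\alpha$ define
$$F_\alpha(M)=(M\otimes\V^{\otimes n})^G.$$
This is an exact functor, and $\Gamma_n$ acts on $F_\alpha(M)$ through $\V^{\otimes n}$. Part i) of the next theorem is Montarani's construction \cite{Mon}. We include the computation to fix the parameters.

\begin{theorem}\label{functor}
\begin{enumerate}
\item[i)] Letting $u_m$ act by $\hat u_m$ makes $F_\alpha(M)$ an $H_n(\lambda)$-module.
\item[ii)] If $M$ is simple, then $F_\alpha(M)$ is irreducible or zero.
\end{enumerate}
\end{theorem}

\begin{proof}
i) Relation \eqref{rel1} is \eqref{weyl}. Multiplying the two tensor factors sends $s_{12}\gamma_1\gamma_2^{-1}$ to $\tr_\V(\gamma)\gamma^{-1}$. So \eqref{weyl} gives
\begin{align*}
\hat x\hat y-\hat y\hat x&=\w([\mathbf x,\mathbf y])+\frac1{2|\Gamma|}\sum_\gamma\tr_L(\gamma)\tr_\V(\gamma)\gamma^{-1}\\
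&=\sum_i\frac1{\delta_i}\Big(\sum_{a,c}\phi(E^i_{ac})\otimes E^i_{ca}+\big(\alpha_i-\tfrac12(\alpha,\epsilon_i)\big)\mathbf 1_i\Big).
\end{align*}
On invariant vectors we have
\begin{equation}\label{inv}
\phi(\xi)=\chi(\xi)-\sum_{l=1}^n\xi_l.
\end{equation}
Substitute this in the $m$-th factor. The term $l=m$ contributes $-\alpha_i\mathbf 1_i/\delta_i$, so the total coefficient of $\mathbf 1_i$ is $\lambda_i/\delta_i$. For $l\ne m$, Schur orthogonality gives
$$\sum_i\frac1{\delta_i}\sum_{a,c}(E^i_{ca})_m(E^i_{ac})_l=\frac1{|\Gamma|}\sum_\gamma s_{ml}\gamma_m\gamma_l^{-1}.$$
This proves \eqref{rel2}.

ii) Put $A=(\W\otimes\End\V^{\otimes n})^G$. If $0\ne f\in F_\alpha(M)$, then $a\mapsto af$ is an equivariant surjection $\W\otimes\End\V^{\otimes n}\to M\otimes\V^{\otimes n}$. Taking invariants gives $Af=F_\alpha(M)$. So it suffices to show that $A$ acts through the image of $H_n(\lambda)$.

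Let $A'\subset A$ be the subalgebra of elements which act through this image. Filter $A$ by degree in the $\hat u$. We prove $A_d\subset A'$ by induction on $d$.

By Schur--Weyl duality, $(\End\V^{\otimes(d+n)})^G$ is spanned by $\Gamma_{d+n}$. So $A_0\subset A'$. By polarization, $A_d/A_{d-1}$ is spanned by the partial traces, over the first $d$ factors, of the elements $g\,\mathbf u^{(1)}_1\cdots\mathbf u^{(d)}_d$ with $g\in\Gamma_{d+n}$. Such a partial trace is a product of elements $\mathbf u_m$, elements of $\Gamma_n$, and traces of words in the $\mathbf u$ and $\gamma$. It therefore remains to prove that $\tr\hat f\in A'$ for each $f\in TL\rtimes\Gamma$ of degree $d>0$, assuming $A_{d-1}\subset A'$.

If $f$ is a commutator, then $\tr\hat f\in A_{d-1}$. Suppose $f$ lies in the ideal generated by $xy-yx$. Then modulo $A_{d-1}$ we have $\tr\hat f\equiv\sum_j\w(f_j)\phi(\xi_j)$, where $\sum_j f_j\otimes\xi_j$ is an invariant of degree $d-2$ in $\C[\mathsf M]\otimes\g$. By \eqref{inv}, this sum acts as an element of $A_{d-2}$.

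Thus $\tr\hat f$ modulo $A'$ depends only on the class of $f$ in $\operatorname{Sym}L\rtimes\Gamma$ modulo commutators. We have $[u,f\gamma]=(u-\gamma u)f\gamma$, and $1-\gamma$ is invertible on $L$ for $\gamma\ne1$. So the class of $f\gamma$ vanishes for $f\in\operatorname{Sym}^dL$ and $\gamma\ne1$. Averaging over $\Gamma$, we are left with $f\in(\operatorname{Sym}^dL)^\Gamma$.

Regard such an $f$ as a symmetric tensor. Its matrix commutes with $\Gamma$, so it has the form $\mathbf f_0=\sum_jf_j\otimes\xi_j\in(\C[\mathsf M]\otimes\g)^G$. We have
$$\tr(\mathbf f_0[\mathbf x,\mathbf y])=0,\qquad\sum_j\xi_j\cdot f_j=0.$$
The first identity holds because symmetric tensors are spanned by the powers $u^d$, and $[\mathbf x,\mathbf y]=[\mathbf u,\mathbf u']$ whenever $\omega(u,u')=1$. The second follows from the invariance of $\mathbf f_0$ and $\tr\operatorname{ad}\xi=0$.

These identities say that the first two terms in the Moyal expansion of $\sum_j\w(f_j)\phi(\xi_j)$ vanish. So this element lies in $A_{d-2}$. By \eqref{inv} it acts as $\chi(\w(\mathbf f_0))-\sum_l\w(\mathbf f_0)_l$. The last sum lies in $A'$, and therefore so does
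$$\chi(\w(\mathbf f_0))\equiv\tr\Big(\hat f\sum_i\frac{\chi_i}{\delta_i}\mathbf 1_i\Big)\equiv\frac{\chi\cdot\delta}{|\Gamma|}\tr\hat f\pmod{A'}.$$
Since $\chi\cdot\delta=\lambda\cdot\delta\ne0$, we get $\tr\hat f\in A'$.
\end{proof}

\section{Construction of the modules $M_b$}

Fix any orientation of the McKay graph. Let $\langle\ ,\ \rangle$ be its Euler form, so that $(\alpha,\eta)=\langle\alpha,\eta\rangle+\langle\eta,\alpha\rangle$. Let $\M_\alpha$ be the stack $R/G$.

The regular holonomic objects of $\mathcal C_\alpha$ are the perverse sheaves on $\M_\alpha$ twisted by the multiplicative local system $\prod_i\det_{V_i}^{\lambda_i}$ on $G$. We work in the corresponding twisted equivariant derived category, and take $\Ext$ there. Determinants are multiplicative in exact sequences, so all the maps below are compatible with the twist.

\subsection{The modules $\theta_\beta$}

Suppose that a point of $R$ has a direct summand of dimension vector $\eta$, with $\lambda\cdot\eta\notin\Z$. The group $\C^*$ which scales this summand fixes the point, and the twisting local system is nontrivial on it. So every twisted holonomic complex has zero stalk and costalk there.

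By Kac's theorem \cite{K1}, the dimension vectors of indecomposable representations are the positive roots, and a positive real root $\beta$ has a unique indecomposable $I_\beta$. We conclude:
\begin{equation}\label{supp}
\parbox{0.8\textwidth}{a twisted complex can have a nonzero stalk or costalk only at a direct sum of indecomposables whose dimension vectors are positive integral roots.}
\end{equation}

\begin{lemma}\label{theta}
Let $\beta\in\Pi$ and $k\ge1$.
\begin{enumerate}
\item[i)] The category $\mathcal C_{k\beta}$ has a unique simple holonomic object $\theta_\beta^{(k)}$. It is regular, and $\Ext^*(\theta_\beta^{(k)},\theta_\beta^{(k)})=H^*(BGL_k)$.
\item[ii)] As a $G$-module, $\theta_\beta=\theta^{(1)}_\beta$ is induced from the character $z^{-n(\beta)}$ of the scalars.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{supp} and Lemma \ref{roots} ii), a twisted complex is the clean extension of its restriction to the orbit of $I_\beta^{\oplus k}$. The stabilizer is an extension of $GL_k$ by a unipotent group, and the twisting local system is trivial on it because $\lambda\cdot\beta\in\Z$. So the orbit carries a unique irreducible twisted equivariant connection. It is regular of rank one, and i) follows.

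By uniqueness, the $\W$-module $\theta_\beta$ does not depend on the orientation. Since $\beta$ is not proportional to $\delta$, there is an edge $\{i,j\}$ with $\delta_i\beta_j\ne\delta_j\beta_i$. Reversing this edge changes the defect $\langle\delta,\beta\rangle$, so we can choose an orientation for which the defect is nonzero.

This quiver has no oriented cycle, and $I_\beta$ is preprojective or preinjective \cite{CB}. Thus $\End I_\beta=\C$ and $\Ext^1(I_\beta,I_\beta)=0$. The orbit of $I_\beta$ is then open and equal to $G/\C^*$. So $\theta_\beta$ is the space of sections of an equivariant line bundle on $G/\C^*$, which proves ii).
\end{proof}

\subsection{Induction}

Let $\bb=(\beta_1,\dots,\beta_r)$ be a sequence in $\Pi$ with sum $\alpha$. Let $\mathcal F_\bb$ be the stack of representations with an increasing filtration whose successive quotients have dimension vectors $\beta_1,\dots,\beta_r$. There are maps
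$$\prod_a\M_{\beta_a}\xleftarrow{\ \pi\ }\mathcal F_\bb\xrightarrow{\ p\ }\M_\alpha.$$
The map $p$ is projective, and $\pi$ is a vector bundle stack of rank $d=-\sum_{a<c}\langle\beta_c,\beta_a\rangle$. Put
$$\Theta=\theta_{\beta_1}\boxtimes\dots\boxtimes\theta_{\beta_r},\qquad P_\bb=p_!\pi^*\Theta[d].$$
This is Lusztig's induction, and it is associative.

The decomposition theorem and the relative hard Lefschetz theorem hold for projective direct images of semisimple regular holonomic $\D$-modules \cite{Moc}. So $P_\bb$ is a direct sum of shifts of simple objects of $\mathcal C_\alpha$, and $M[j]$ occurs as often as $M[-j]$.

Let $K_\alpha$ be the free $\Z[v^{\pm1}]$-module on the simple objects which occur in some $P_\bb$, with $v$ acting as the shift. The class $[P_\bb]\in K_\alpha$ is invariant under $v\mapsto v^{-1}$. Define a bilinear form on $K_\alpha$ by
$$(M,M')=\sum_j\dim\Ext^j(M,M')\,v^{-j}\ \in\ \delta_{M,M'}+v^{-1}\N[[v^{-1}]].$$
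By the invariance just noted, the same sum computes $([P_\bb],[P_{\bb'}])$.

\begin{lemma}\label{pair}
We have $([P_\bb],[P_{\bb'}])=(e_\bb,e_{\bb'})$. Moreover, each simple constituent $M$ has a sign $\sigma(M)$ such that $M[j]$ occurs in $P_\bb$ only if $(-1)^j=\sigma(M)\sigma(\bb)$.
\end{lemma}

\begin{proof}
The space $\Ext^j(P_\bb,P_{\bb'})$ is dual to $H_c^{-j}(\M_\alpha,P_\bb\otimes\mathbb DP_{\bb'})$. By base change, the latter is the compactly supported cohomology of $\mathcal F_\bb\times_{\M_\alpha}\mathcal F_{\bb'}$ with coefficients in the pullback of $\Theta\boxtimes\mathbb D\Theta'[d+d']$.

Stratify this stack by the relative position of the two filtrations. The relative position is a matrix $(\eta_{ac})$ of dimension vectors, with row sums $\beta_a$ and column sums $\beta'_c$. On a stratum we may split both filtrations simultaneously. Representations and their automorphisms are then block matrices, with blocks from $(a',c')$ to $(a,c)$ allowed for $a\le a'$ and $c\le c'$.

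Forget the blocks with $a<a'$ and $c<c'$. This presents the stratum as a vector bundle stack over the fiber product, over $\prod\M_{\eta_{ac}}$, of the stack of filtered rows and the stack of filtered columns. The coefficients are pulled back from this fiber product. So, up to shift, the stratum contributes the compactly supported cohomology of $\prod\M_{\eta_{ac}}$ with coefficients in a tensor product of two oppositely twisted complexes.

By \eqref{supp}, the contribution vanishes unless every $\eta_{ac}$ is a sum of positive integral roots. By the definition of $\Pi$, each row and each column then has a single nonzero entry. So only the strata of the permutations $w$ in \eqref{form} contribute.

The stratum of $w$ is a vector bundle stack over $\prod_a\M_{\beta_a}$ of rank
$$d_w=-\sum_{a<c,\ w(a)<w(c)}\langle\beta_c,\beta_a\rangle.$$
By Lemma \ref{theta} i), it contributes $(1-v^{-2})^{-r}v^{2d_w-d-d'}$, and
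$$2d_w-d-d'=\sum_{a<c,\ w(a)>w(c)}(\beta_a,\beta_c).$$
All these contributions lie in degrees $j$ with $(-1)^j=\sigma(\bb)\sigma(\bb')$. So the connecting maps between strata vanish, and we obtain \eqref{form}.

Finally, if $M[j]$ occurs in $P_\bb$ and $M[j']$ occurs in $P_{\bb'}$, then $\Ext^{j-j'}(P_\bb,P_{\bb'})\ne0$. This gives the statement about signs.
\end{proof}

\begin{theorem}\label{canon}
The assignment $e_\bb\mapsto[P_\bb]$ defines a $\Z[v^{\pm1}]$-linear map $\mathbf f_\Z\to\bigoplus_\alpha K_\alpha$. It sends each $b\in\B$ to $\pm[M_b]$, where $M_b$ is a simple object of $\mathcal C_{|b|}$.
\end{theorem}

\begin{proof}
For a nonzero element of $K_\alpha\otimes\Q(v)$, the pairing with itself has positive leading coefficient. So by Lemma \ref{pair} the radical of \eqref{form} maps to zero, and we get an isometric map on $\mathbf f$.

By Lemma \ref{theta} i), the image of $e_\beta^k$ is $m(v)[\theta_\beta^{(k)}]$ for some $m(v)\in\N[v^{\pm1}]$. Comparing norms gives
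$$m(v)^2\prod_{s=1}^k(1-v^{-2s})^{-1}=(e_\beta^k,e_\beta^k)=[k]!^2\prod_{s=1}^k(1-v^{-2s})^{-1},$$
so $m(v)=[k]!$. By associativity, a product of divided powers maps to the class of the complex induced from the corresponding $\theta_\beta^{(k)}$. So $\mathbf f_\Z$ maps into $\bigoplus_\alpha K_\alpha$.

Write the image of $b$ as $\sum_Mc_M[M]$. Since $(b,b)\in1+v^{-1}\Z[[v^{-1}]]$, all $c_M$ lie in $\Z[v^{-1}]$, and the squares of their constant terms sum to $1$. They are also invariant under $v\mapsto v^{-1}$. So one of them is $\pm1$ and the others vanish.
\end{proof}

\section{The finite dimensional representations}

\subsection{The main theorem}

For $\alpha\in\Z^I$ put $\Lambda_\alpha(\eta)=\lambda\cdot\eta+(\alpha,\eta)$. Let $\B_n$ be the set of $b\in\B$ such that, for $\alpha=|b|$,
$$n(\alpha)=n,\qquad\Lambda_\alpha(\beta)\ge0\ \text{ for all }\beta\in\Pi,\qquad b\in\B(\Lambda_\alpha).$$
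Let $g\in\Gamma_n$ have cycles of lengths $k_j$, with cycle products $\gamma_j\in\Gamma$. For a sequence $\bb$ in $\Pi$ define
\begin{equation}\label{Phi}
\Phi_\bb(g)=\sigma(\bb)\,\CT\Big[\prod_az_a^{-\lambda\cdot\beta_a-1}\prod_{a<c}(z_c^{-1}-z_a^{-1})^{(\beta_a,\beta_c)}\prod_j\sum_a\beta_a(\gamma_j)z_a^{k_j}\Big].
\end{equation}
Here we expand in powers of $z_c/z_a$ for $a<c$, and $\CT$ is the constant term.

\begin{theorem}\label{main}
Assume \eqref{pos}.
\begin{enumerate}
\item[i)] For $b\in\B_n$, the $H_n(\lambda)$-module $Y_b=F_{|b|}(M_b)$ is irreducible and finite dimensional. Every irreducible finite dimensional $H_n(\lambda)$-module is isomorphic to $Y_b$ for exactly one $b\in\B_n$.
\item[ii)] If $b=\sum_\bb c_\bb e_\bb$ in $U(\n)$, then the character of $\Gamma_n$ on $Y_b$ is
$$\ch Y_b=\pm\sum_\bb c_\bb\Phi_\bb.$$
These characters are linearly independent.
\end{enumerate}
\end{theorem}

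The sign in ii) is determined by $\dim Y_b>0$.

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Computing the character of $F_\alpha(P_\bb)$}

\begin{lemma}\label{euler}
Let $\bb$ have sum $\alpha$, with $n(\alpha)=n$. Then the spaces $F_\alpha(H^jP_\bb)$ are finite dimensional, and
$$\sum_j(-1)^j\ch F_\alpha(H^jP_\bb)=\sigma(\bb)\Phi_\bb.$$
\end{lemma}

\begin{proof}
Fix a flag of type $\bb$. Let $G^+\subset G$ be its stabilizer, $G^0$ a Levi subgroup, and $\mathfrak u$ the nilradical of $\operatorname{Lie}G^+$. Decompose $R=R_-\oplus R_0\oplus R_+$ into its block lower, diagonal and upper parts. Consider the $\D(R)$-module
$$\mathcal N=\Delta(R_-)\boxtimes\Theta\boxtimes\C[R_+],$$
where $\Delta$ is the delta function module at $0$. The operators $\phi-\chi$ integrate to an action of $G^+$ on $\mathcal N$.

The complex $P_\bb$ is the direct image, along $G/G^+\times R\to R$, of a $\D$-module whose underlying equivariant sheaf is $G\times^{G^+}\mathcal N$. Compute it by the relative de Rham complex. Its terms have fibers $\wedge^j\mathfrak u\otimes\mathcal N$ and lie in degrees $j-\dim\mathfrak u$. For a $G^+$-module $Z$ and a finite dimensional $G$-module $E$,
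$$\big(H^*(G/G^+,G\times^{G^+}Z)\otimes E\big)^G=H^*(\mathfrak u,Z\otimes E)^{G^0}.$$
So the groups $(H^*P_\bb\otimes E)^G$ are computed, through spectral sequences, from the spaces
\begin{equation}\label{terms}
(\wedge^i\mathfrak u^*\otimes\wedge^j\mathfrak u\otimes\mathcal N\otimes E)^{G^0},\quad\text{placed in degree }i+j-\dim\mathfrak u.
\end{equation}

Let $T=(\C^*)^r\subset G^0$ be the group of block scalars $(z_1,\dots,z_r)$. By Lemma \ref{theta} ii), $\Theta$ is induced from a character of $T$. So by Frobenius reciprocity we may compute \eqref{terms} by dropping $\Theta$ and taking a weight space of $T$.

Put $z_{ac}=z_c/z_a$ for $a<c$. The space $R_+^*\oplus R_-$ has the weight $z_{ac}$ with multiplicity $m_{ac}=2\beta_a\cdot\beta_c-(\beta_a,\beta_c)$. Under $\phi$, the Lie algebra of $T$ acts trivially on $\Theta$, and on $\Delta(R_-)\boxtimes\C[R_+]$ with character
$$\prod_{a<c}z_{ac}^{m_{ac}/2}(1-z_{ac})^{-m_{ac}}.$$
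Its weight spaces are finite dimensional, and hence so are the spaces \eqref{terms}. The twist by $-\chi$ contributes $\prod_az_a^{-\chi\cdot\beta_a}$. The exterior algebras, with their signs, contribute
$$\prod_{a<c}z_{ac}^{-\beta_a\cdot\beta_c}(1-z_{ac})^{2\beta_a\cdot\beta_c}.$$
Since $\chi\cdot\beta_a=\lambda\cdot\beta_a+1+\frac12\sum_{c\ne a}(\beta_a,\beta_c)$, the product of the three factors is
$$\prod_az_a^{-\lambda\cdot\beta_a-1}\prod_{a<c}(z_c^{-1}-z_a^{-1})^{(\beta_a,\beta_c)}.$$
So $\sum_j(-1)^j\dim(H^jP_\bb\otimes E)^G$ is the constant term of this product times the character of $T$ on $E$.

Apply this to the multiplicity spaces of the irreducible representations of $\Gamma_n$ in $\V^{\otimes n}$. The trace of $g\,z^{\otimes n}$ on $\V^{\otimes n}$, for $z\in T$, is $\prod_j\sum_a\beta_a(\gamma_j)z_a^{k_j}$. The lemma follows.
\end{proof}

\subsubsection{Computing the character of $Y_b$}

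By Lemma \ref{euler}, $F_\alpha(M)$ is finite dimensional for every basis element $M$ of $K_\alpha$. Consider the additive map on $K_\alpha$ given by
$$v^j[M]\mapsto\sigma(M)\ch F_\alpha(M).$$
By Lemmas \ref{pair} and \ref{euler}, it sends $[P_\bb]$ to $\Phi_\bb$. It factors through $v=1$. Composing with the map of Theorem \ref{canon}, we get a linear map on the part of $U(\n)$ whose degrees have sum $\alpha$. This map sends $e_\bb$ to $\Phi_\bb$ and $b$ to $\pm\ch F_\alpha(M_b)$. This proves the formula in Theorem \ref{main} ii).

\subsubsection{Comparison with the basic representation}

Let $\bar Q=\Z^I/\Z\delta$, and write $\bar\eta$ for the class of $\eta$. This is the root lattice of a simple Lie algebra $\mathfrak s$, with Cartan subalgebra $\mathfrak h=\C\otimes\bar Q$. By \cite{FK}, the basic representation of the affine algebra $\hat{\mathfrak s}$ is
$$\mathbb V=\operatorname{Sym}(\mathfrak h\otimes\tau^{-1}\C[\tau^{-1}])\otimes\bigoplus_{\kappa\in\bar Q}\C|\kappa\rangle.$$
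The $|\kappa\rangle$ are its extremal vectors, and $|\kappa\rangle$ has degree $\frac12(\kappa,\kappa)$. Let $\mathbb V_n$ be the subspace of $\mathfrak h$-weight $0$ and degree $n$.

For a real root $\eta$, the vertex operator is
$$X(\eta,z)=\exp\Big(\sum_{k>0}\frac{\bar\eta\tau^{-k}}kz^k\Big)\exp\Big(-\sum_{k>0}\frac{\bar\eta\tau^{k}}kz^{-k}\Big)S_\eta(z),$$
where $S_\eta(z)|\kappa\rangle=\varepsilon(\bar\eta,\kappa)z^{(\eta,\kappa)}|\kappa+\bar\eta\rangle$. Here $\varepsilon$ is a bimultiplicative sign with $\varepsilon(\kappa,\kappa')\varepsilon(\kappa',\kappa)=(-1)^{(\kappa,\kappa')}$.

If $\eta$ is integral, let $e_\eta$ be the coefficient of $z^{\lambda\cdot\eta-1}$ in $X(\eta,z)$. It is a root vector of $\hat{\mathfrak s}$, which adds $\bar\eta$ to the weight and $\lambda\cdot\eta$ to the degree. Let $\mathfrak a\subset\hat{\mathfrak s}$ be generated by the Cartan subalgebra and all the $e_\eta$. Let $\mathbb V^{\mathfrak a}$ be the $\mathfrak a$-submodule of $\mathbb V$ generated by all the $|\kappa\rangle$.

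\begin{theorem}[Bezrukavnikov--Losev \cite{BL}, conjectured in \cite{E1}]\label{count}
If $\lambda\cdot\delta\ne0$, the number of irreducible finite dimensional $H_n(\lambda)$-modules is $\dim(\mathbb V^{\mathfrak a}\cap\mathbb V_n)$.
\end{theorem}

In \cite{E1} the parameters are $\lambda/(\lambda\cdot\delta)$ and $k=-1/(\lambda\cdot\delta)$. The equation $\lambda\cdot\eta=m$, with $\eta$ a real root and $m\in\Z$, becomes the equation of a singular hyperplane defining $\mathfrak a$ there. The theorem is phrased in \cite{BL} for spherical subalgebras of finite homological dimension. The derived equivalences of \cite{GL} for integral shifts of the parameters, which do not change $\mathfrak a$, give the statement above.

The map from integral real roots $\eta$ to the roots of the vectors $e_\eta$ is the restriction of a linear isometry. So by Lemma \ref{roots} i), the $e_{\pm\beta}$, $\beta\in\Pi$, satisfy the Chevalley--Serre relations after rescaling the $e_{-\beta}$. In particular, $\n$ acts on $\mathbb V$. By Lemma \ref{roots} iii), these elements and the Cartan subalgebra generate $\mathfrak a$.

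\begin{lemma}\label{basis}
The vectors $b\,|-\bar\alpha\rangle$, where $b\in\B_n$ and $\alpha=|b|$, form a basis of $\mathbb V^{\mathfrak a}\cap\mathbb V_n$.
\end{lemma}

\begin{proof}
The function $\Lambda_\alpha$ depends only on $\kappa=\bar\alpha$, so write it as $\Lambda_\kappa$. The coroot of $e_\beta$ acts on $|-\kappa\rangle$ by $-\Lambda_\kappa(\beta)$. The corresponding reflection takes $|-\kappa\rangle$ to a multiple of $|-\kappa'\rangle$, where $\kappa'=\kappa-\Lambda_\kappa(\beta)\bar\beta$. We have $\Lambda_{\kappa'}=\Lambda_\kappa\circ s_\beta$.

The function $\Lambda_\kappa$ is negative on only finitely many positive integral real roots. Indeed, by \eqref{pos}, either $\lambda\cdot\delta\notin\Q$ and there are finitely many integral real roots, or $\Lambda_\kappa(\delta)=\lambda\cdot\delta>0$. By Lemma \ref{roots} iii), reflecting in a $\beta\in\Pi$ with $\Lambda_\kappa(\beta)<0$ lowers this number by one. So $\mathbb V^{\mathfrak a}$ is generated by the $|-\kappa\rangle$ with $\Lambda_\kappa\ge0$ on $\Pi$.

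Such a vector is killed by each $e_{-\beta}$, because $X(-\beta,z)|-\kappa\rangle$ involves only powers $z^j$ with $j\ge(\kappa,\beta)$. The action is integrable, so the vector generates the irreducible module of lowest weight $-\Lambda_\kappa$ \cite[Corollary 10.4 and Lemma 9.10]{K2}. The sum of these modules is direct, since their lowest vectors are linearly independent.

Hence the vectors $b\,|-\kappa\rangle$ with $b\in\B(\Lambda_\kappa)$ form a basis of $\mathbb V^{\mathfrak a}$. For $\alpha=|b|$, such a vector has weight $\bar\alpha-\kappa$ and degree $\frac12(\kappa,\kappa)+\lambda\cdot\alpha$. It lies in $\mathbb V_n$ exactly when $\kappa=\bar\alpha$ and $n(\alpha)=n$.
\end{proof}

Following \cite{FJW}, define a linear map $\rho$ from class functions on $\Gamma_n$ to $\mathbb V_n$ by
$$\rho(f)=\frac1{|\Gamma_n|}\sum_gf(g)\prod_j\Big(\sum_i\tr_{N_i}(\gamma_j^{-1})\,\bar\epsilon_i\tau^{-k_j}\Big)|0\rangle.$$
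For any $\eta_1,\eta_2,\ldots\in\C^I$, it sends the function $g\mapsto\prod_j\eta_{k_j}(\gamma_j)$ to the degree $n$ part of $\exp(\sum_k\bar\eta_k\tau^{-k}/k)|0\rangle$.

Let $\bb$ have sum $\alpha$, with $n(\alpha)=n$. Normal ordering gives
\begin{multline*}
X(\beta_1,z_1)\cdots X(\beta_r,z_r)|-\bar\alpha\rangle\\
=s\,\sigma(\bb)\prod_az_a^{-2}\prod_{a<c}(z_c^{-1}-z_a^{-1})^{(\beta_a,\beta_c)}\exp\Big(\sum_{k,a}\frac{\bar\beta_a\tau^{-k}}kz_a^k\Big)|0\rangle.
\end{multline*}
Here $s\,\sigma(\bb)=\prod_{a<c}\varepsilon(\bar\beta_a,\bar\beta_c)\prod_a\varepsilon(\bar\beta_a,-\bar\alpha)$, and the sign $s$ does not change when $\bb$ is reordered. Take the coefficient of $\prod_az_a^{\lambda\cdot\beta_a-1}$ and compare with \eqref{Phi}, using $\eta_k=\sum_az_a^k\beta_a$. We obtain $\rho(\Phi_\bb)=s\,e_\bb|-\bar\alpha\rangle$. Therefore
\begin{equation}\label{key}
\rho(\ch Y_b)=\pm\,b\,|-\bar\alpha\rangle\qquad(b\in\B_n,\ \alpha=|b|).
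\end{equation}

\subsubsection{Conclusion}

By \eqref{key} and Lemma \ref{basis}, the characters of the $Y_b$, $b\in\B_n$, are linearly independent. So these modules are nonzero and pairwise nonisomorphic. They are irreducible by Theorem \ref{functor} ii). Their number is $\dim(\mathbb V^{\mathfrak a}\cap\mathbb V_n)$, so by Theorem \ref{count} there are no others. This proves Theorem \ref{main}. \qed

\subsection{Example}

If $b=e_\beta\in\B_n$, then $n=\lambda\cdot\beta+1$ and $Y_b=\V^{\otimes n}$ as a $\Gamma_n$-module. This is one of the representations of \cite{EM}.

Next let $b=e_\beta e_{\beta'}\in\B_n$, where $s=-(\beta,\beta')\in\{1,2\}$. Then $n=\lambda\cdot(\beta+\beta')+2-s$. Put $m=\lambda\cdot\beta'+1-s$. Formula \eqref{Phi} gives
$$\dim Y_b=\sum_{j=0}^m\binom{m-j+s-1}{s-1}\binom nj(\delta\cdot\beta)^{n-j}(\delta\cdot\beta')^j.$$

For $\Gamma=\Z/2$, the rational Cherednik algebra of type $B_n$ with parameters $c_1,c_2$ corresponds to $\lambda=\frac1{2c_1}(1-2c_2,\,1+2c_2)$. Take $n=2$. If $c_1=c_2=\frac12$, then $\B_2=\{e_{\epsilon_0}e_{\epsilon_1}\}$, and the formula gives dimension $4$. If $c_1=c_2=\frac34$, then $\Pi=\{(2,1),(1,2)\}$ and $\B_2=\{e_{(2,1)}\}$, which gives dimension $9$. These are the known dimensions of the spherical irreducible module at these parameters.

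\section{Application to the dDAHA of type $BC_n$}

Let $\mathbb H=\mathbb H(t,1,k_2,k_3)$ be the dDAHA of type $BC_n$, with generators $X_i$, $\tilde y_i$ and the Weyl group $W$, as in \cite[Section 3]{EFM}. Put $N=p+q$ and $K=GL_p\times GL_q$. Let $\chi_0$ be the character $q\tr_{\C^p}-p\tr_{\C^q}$ of $\operatorname{Lie}K$, and let $\mathfrak k_0\subset\operatorname{Lie}K$ be the traceless subalgebra.

For a $\zeta\chi_0$-twisted $\D$-module $M$ on $GL_N/K$, let $F^\zeta_{n,p,\mu}(M)$ be the subspace of $M\otimes(\C^N)^{\otimes n}$ on which $\mathfrak k_0$ acts by $\mu\chi_0$. By \cite[Theorem 5.1]{EFM}, it is an $\mathbb H$-module with
\begin{equation}\label{efm}
t=\frac{2n}N+(\zeta+\mu)(q-p),\qquad k_2=p-q-\zeta N,\qquad k_3=(\zeta-\mu)N.
\end{equation}
We allow $p$ or $q$ to be zero. The case $t\in\Q_{<0}$ reduces to $t\in\Q_{>0}$ by a sign twist, as in Section 2.

\begin{theorem}\label{bc}
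Let $t\notin\Q_{\le0}$. Every irreducible finite dimensional $\mathbb H$-module on which the $X_i$ are unipotent is isomorphic to $F^\zeta_{n,p,\mu}(M)$, for some $p,q,\zeta,\mu$ and some simple twisted $\D$-module $M$ supported on the closure of a unipotent $K$-orbit.
\end{theorem}

\begin{proof}
Completing at $X=1$ identifies these modules, compatibly with the action of $W$, with the irreducible finite dimensional modules over the rational Cherednik algebra of type $B_n$; see \cite[Section 6]{EFM} and \cite{E2}. Setting $X=1$ in the formula for $[\tilde y_i,X_i]$ shows that this algebra is $H_n(\lambda)$, with $\Gamma=\Z/2$ and
$$\lambda=\tfrac12(t-2k_2-k_3,\ t+2k_2+k_3).$$
So our module corresponds to some $Y_b$. Write $|b|=(p,q)$, and define $\zeta,\mu$ by the last two equations in \eqref{efm}. The equation $n(|b|)=n$ is then equivalent to the first one, and we find
\begin{equation}\label{chi}
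\chi=\frac nN\tr_{\C^N}+(\zeta+\mu)\chi_0.
\end{equation}

Use the cyclic orientation. Then $G=K$, the space $R$ consists of the block antidiagonal $N\times N$ matrices, and $\tr_R\xi=0$ for all $\xi$. The indecomposables $I_\beta$ are nilpotent. So $M_b$ is supported on the nilpotent cone, and hence on the closure of a single orbit.

The map $x\mapsto(1+x)K$ is a $K$-equivariant open embedding of $\{x\in R:\det(1+x)\ne0\}$ into $GL_N/K$. The matrix $X$ of \cite{EFM} pulls back to $(1+x)(1-x)^{-1}$, so the nilpotent cone maps onto the closed unipotent variety. The section $1+x$ trivializes the twist. Thus $M_b$ gives a simple twisted $\D$-module $M$ on $GL_N/K$, on which $\xi\in\operatorname{Lie}K$ acts by $\phi(\xi)-\zeta\chi_0(\xi)$.

By \eqref{chi}, $F^\zeta_{n,p,\mu}(M)=Y_b$ as a $W$-module. The $X_i$ are unipotent on it, because $M$ has unipotent support. The $W$-characters of the irreducible modules are linearly independent by Theorem \ref{main} ii). So $F^\zeta_{n,p,\mu}(M)$ is irreducible and corresponds to $Y_b$.
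\end{proof}

\begin{remark}
On any finite dimensional $\mathbb H$-module the eigenvalues of the $X_i$ are $\pm1$. By the same completion argument \cite{E2}, an irreducible one is induced from an outer tensor product of irreducible finite dimensional modules over $H_m(\lambda)$ and $H_{n-m}(\lambda')$, where $\lambda'=\frac12(t-k_3,\,t+k_3)$. So Theorem \ref{main} gives the $W$-characters of all of them.
\end{remark}

\begin{thebibliography}{RSVV}

\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. 223 (2021).

\bibitem[CEE]{CEE} D. Calaque, B. Enriquez, P. Etingof, \emph{Universal KZB equations: the elliptic case}, Progr. Math. 269, Birkh\"auser, 2009.

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Lectures on representations of quivers}, Oxford, 1992.

\bibitem[CBH]{CBH} W. Crawley-Boevey, M. Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. 92 (1998).

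\bibitem[E1]{E1} P. Etingof, \emph{Symplectic reflection algebras and affine Lie algebras}, Mosc. Math. J. 12 (2012).

\bibitem[E2]{E2} P. Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).

\bibitem[EFM]{EFM} P. Etingof, R. Freund, X. Ma, \emph{A Lie-theoretic construction of some representations of the degenerate affine and double affine Hecke algebras of type $BC_n$}, Represent. Theory 13 (2009).

\bibitem[EG]{EG} P. Etingof, V. Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

\bibitem[EM]{EM} P. Etingof, S. Montarani, \emph{Finite dimensional representations of symplectic reflection algebras associated to wreath products}, Represent. Theory 9 (2005).

\bibitem[FJW]{FJW} I. Frenkel, N. Jing, W. Wang, \emph{Vertex representations via finite groups and the McKay correspondence}, Int. Math. Res. Not. (2000), no. 4.

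\bibitem[FK]{FK} I. Frenkel, V. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. 62 (1980).

\bibitem[G]{Gan} W. L. Gan, \emph{Reflection functors and symplectic reflection algebras for wreath products}, Adv. Math. 205 (2006).

\bibitem[GG]{GG} W. L. Gan, V. Ginzburg, \emph{Deformed preprojective algebras and symplectic reflection algebras for wreath products}, J. Algebra 283 (2005).

\bibitem[GL]{GL} I. Gordon, I. Losev, \emph{On category $\mathcal O$ for cyclotomic rational Cherednik algebras}, J. Eur. Math. Soc. 16 (2014).

\bibitem[K1]{K1} V. Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. 56 (1980).

\bibitem[K2]{K2} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

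\bibitem[LY]{LY} G. Lusztig, Z. Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).

\bibitem[Moc]{Moc} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).

\bibitem[Mon]{Mon} S. Montarani, \emph{Representations of Gan--Ginzburg algebras}, Selecta Math. 16 (2010).

\bibitem[RSVV]{RSVV} R. Rouquier, P. Shan, M. Varagnolo, E. Vasserot, \emph{Categorifications and cyclotomic rational double affine Hecke algebras}, Invent. Math. 204 (2016).

\bibitem[SV]{SV} P. Shan, E. Vasserot, \emph{Heisenberg algebras and rational double affine Hecke algebras}, J. Amer. Math. Soc. 25 (2012).

\bibitem[We]{We} B. Webster, \emph{A categorical action on quantized quiver varieties}, Math. Z. 292 (2019).

\end{thebibliography}
\end{document}
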